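\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\VV{\mathcal{V}}
\newcommand\HH{\mathcal{H}}
\newcommand\OO{\mathcal{O}}
\newcommand\LL{\mathfrak{L}}
\newcommand\BB{\mathfrak{B}}
\newcommand\vv{\mathbf{v}}
\newcommand\tK{\widetilde{K}}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\inv{inv}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{terminology}{Terminology}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

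\title{Nilpotent extensions with prescribed inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We realize every finite nilpotent group as a Galois group over every
  number field in such a way that all inertia groups are generated by
  conjugates of elements of a given generating set. More generally, we
  solve split embedding problems with nilpotent kernel under this
  constraint. It follows that every finite $2$-group is the Galois group
  of an unramified extension of infinitely many real and infinitely many
  imaginary quadratic fields. An example shows that arbitrary local
  conditions cannot be imposed in addition.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field with absolute Galois group $G_k$, and let $G$ be a
finite group with generators $g_1,\dots,g_d$. We look for continuous
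surjections $\varphi:G_k\to G$ such that, for the inertia group $I_v$ at each
finite place $v$,
\begin{equation}\label{eq:inertia}
  \text{$\varphi(I_v)$ is trivial or conjugate to one of
    $\langle g_1\rangle,\dots,\langle g_d\rangle$.}
\end{equation}
Over $\QQ$, no such surjection exists unless the conjugates of the $g_a$
generate $G$, by Minkowski's theorem. We prove that for nilpotent $G$ there is
no other obstruction.

The classical constructions climb a central series of $G$, and at each step
they introduce new primes whose inertia lies in the current layer. Condition
\eqref{eq:inertia} rules this out in general. We use instead many primes for
each generator, and we exploit global duality to move local obstructions from
one of these primes to another until they cancel.

\subsection*{Background}

Scholz and Reichardt realized all $p$-groups for odd $p$ as Galois groups over
$\QQ$. Shafarevich proved that every split embedding problem with nilpotent
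kernel over a number field has a surjective solution, and he deduced the
realizability of all solvable groups; see \cite[Chapter~IX, \S 6]{NSW}. For
nilpotent groups, Harpaz and Wittenberg \cite{HW} showed by descent and
fibration arguments that the possible behaviour at finitely many given places
is governed by the Brauer--Manin obstruction. These results do not confine the
inertia at the remaining places to a given generating set.

Conditions of type \eqref{eq:inertia} at all places outside a finite set amount
to strong approximation on the classifying stack of $G$, for which Loughran and
Santens \cite{LS} have proposed a conjecture in connection with Malle's
conjecture. A more concrete problem is studied by K\"onig, Rabayev and Sonn
\cite{KRS} and by K\"onig, Neftin and Sonn \cite{KNS}: if $G$ is generated by
elements of order dividing $e$, is there a tame $G$-extension of $\QQ$ all of
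whose ramification indices divide $e$?

Behind this question lies the conjecture that every finite group is the Galois
group of an unramified extension of some quadratic field; see \cite{KNS}, and
see \cite{Wood} for quantitative predictions. For abelian $2$-groups, it follows
from the work of Smith \cite{Smith} on class groups, which Koymans and Pagano
\cite{KP} adapted to cyclic fields of odd prime degree. Particular non-abelian
$2$-groups are treated in \cite{Lemmermeyer, Alberts}, for example. Arbitrary
$p$-groups, and even solvable groups, have been realized by unramified
extensions of fields whose degree grows with the group \cite{Ozaki, Kim}. As far
as we know, the conjecture was open for general $2$-groups.

\subsection*{Our results}

We work in the setting of Shafarevich's theorem.

\begin{theorem}\label{thm:main}
  Let $K/k$ be a finite Galois extension of number fields with group $Q$. Let
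  $N$ be a finite nilpotent group with an action of $Q$, generated by the
  $Q$-orbits of non-trivial elements $g_1,\dots,g_d$. Let $S$ be a finite set of
  places of $k$ containing the archimedean places and those ramified in $K$.

  Then $G_k\to Q$ lifts to a continuous surjection $\varphi:G_k\to N\rtimes Q$
  with the following properties.
  \begin{enumerate}
  \item For $v\in S$, the group $\varphi(G_v)$ is conjugate to a subgroup of $Q$.
  \item If $\varphi$ is ramified at $v\notin S$, then the ramification is tame,
    and $\varphi(G_v)=\varphi(I_v)$ is conjugate to $\langle g_a\rangle$ for
    some $a$.
  \item Each $a\in\{1,\dots,d\}$ occurs in \textup{(2)} for at least one $v$.
  \end{enumerate}
\end{theorem}

The case $K=k$ solves \eqref{eq:inertia} for all nilpotent groups and all
generating sets. In particular, the question of \cite{KRS, KNS} has a positive
answer for nilpotent groups. Our second result proves the conjecture on quadratic
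fields for all $2$-groups.

\begin{theorem}\label{thm:unramified}
  Let $k$ be a number field, $p$ a prime and $H$ a finite $p$-group. Then
  infinitely many cyclic extensions of $k$ of degree $p$ have a Galois extension
  with group $H$ that is unramified at all places.

  Every finite $2$-group occurs in this way over infinitely many real and over
  infinitely many imaginary quadratic fields.
\end{theorem}

We also determine which pairs of $2$-groups occur as $\Gal(L/\QQ)\supset
\Gal(L/F)$ with $F$ quadratic and $L/F$ unramified; see
Corollary~\ref{cor:pairs}. All our results are unconditional.

\subsection*{Techniques}

It is enough to treat relatively free nilpotent groups, and we argue by
induction on the class. Each ramified prime has a \emph{colour}, namely the
generator to which its inertia is sent. As in the work of Scholz, we want all
ramified primes to have trivial Frobenius. In class $c$, the failure of this
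condition at a prime is a Lie polynomial of degree $c$, its \emph{defect}.

The number of defects grows with the number of primes. But there is only one
sum of defects for each colour, and a variant of Shafarevich's shrinking
argument makes these sums vanish. It remains to redistribute the defects among
primes of the same colour.

For this, we exchange a prime for another one whose Frobenius differs by a
$c$-fold commutator. Poitou--Tate duality describes the effect on all defects, up
to terms that we cannot control. Our Comparison Lemma~\ref{lem:comparison} shows
that, in the presence of $n$ earlier primes, these terms can be specified by
$O(n^{c-1})$ bits, whereas we are free to choose about $n^c$ bits. Hence a random
choice prevails.

The idea of playing a governed invariant of many primes against uncontrolled
invariants of fewer primes is due to Smith \cite{Smith}. The Lie polynomials that
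appear are arithmetic Milnor invariants in the sense of Morishita
\cite{Morishita}, and the cyclic symmetry used in Lemma~\ref{lem:equidistribution}
is modelled on the description of Milnor invariants of string links by trees
\cite{HM}. No results from these three works are needed in the proofs.

\subsection*{Local conditions}

Theorem~\ref{thm:main} allows us to impose the local behaviour on $S$ of any
homomorphism $G_k\to G$ that is unramified outside $S$; see
Corollary~\ref{cor:local}. Example~\ref{exa:obstruction} shows that arbitrary
local conditions may be incompatible with \eqref{eq:inertia}, because of a
reciprocity law. We do not answer the following question, which is the full
nilpotent case of the strong approximation problem mentioned above.

\begin{question}
  Let $G$ be nilpotent. Is the Brauer--Manin obstruction of \cite{LS} the only
  obstruction to finding $\varphi:G_k\to G$ with given restrictions at the places
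  of a sufficiently large finite set $S$ and satisfying \eqref{eq:inertia}
  outside $S$?
\end{question}

\begin{terminology}
  For a place $v$ of $k$, we write $I_v\subset G_v\subset G_k$ for a choice of
  inertia and decomposition groups. Homomorphisms and cocycles on Galois groups
  are continuous. The lower central series of a group $\Gamma$ is
  $\Gamma=\gamma_1(\Gamma)\supset\gamma_2(\Gamma)\supset\cdots$. We often use that
  a subset of a nilpotent group generates it as soon as it generates the
  abelianization. A \emph{Lie monomial} is an iterated bracket of variables. We
  put $[n]=\{1,\dots,n\}$.
\end{terminology}

\section{Nilpotent extensions with restricted ramification}\label{sec:setup}

Fix integers $C\ge 1$ and $m\ge 2$, and put
\begin{equation*}
  m_c:=m\cdot C!/c!\quad (0\le c\le C),\qquad M:=m_0\cdot C!.
\end{equation*}
For a finite set $I$, let $F(I)$ be the free group on letters $t_i$, for $i\in I$.
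The Magnus expansion $t_i\mapsto 1+X_i$ maps it to the ring of non-commutative
power series over $\ZZ$. Let $U_c(I)$ be its image modulo $m_c$ and terms of
degree $>c$, and let $U(I)$ be its image modulo $m_0$ and terms of degree $>C$.

Since we may substitute for the $X_i$ any series without constant term, $U_c(I)$
and $U(I)$ are the free groups on $I$ in varieties of groups $\VV_c\subset\VV$.
They are finite and nilpotent, of exponent dividing $M$. For $c\ge 1$, let
$\LL_c(I)$ be the span of the Lie monomials of degree $c$ in
$(\ZZ/m_c)\langle X_i:i\in I\rangle$. Then
\begin{equation*}
  \gamma_c(U_c(I))=1+\LL_c(I)
\end{equation*}
is central in $U_c(I)$. The moduli $m_c$ are chosen for the sake of the following
lemma.

\begin{lemma}\label{lem:lie}
  Let $1\le c\le C$. If $y\in F(I)$ is trivial in $U_{c-1}(I)$, then its image in
  $U_c(I)$ lies in $1+\LL_c(I)$.
\end{lemma}

\begin{proof}
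  Let $u$ be the part of degree $c$ of the expansion of $y$. This expansion is
  group-like for the coproduct $X_i\mapsto X_i\otimes1+1\otimes X_i+X_i\otimes
  X_i$, and its parts of degree $1,\dots,c-1$ vanish modulo $m_{c-1}$. Hence,
  modulo $m_{c-1}$, the element $u$ is primitive for the coproduct in which the
  $X_i$ are primitive. Dynkin's bracketing operator multiplies primitive elements
  of degree $c$ by $c$, over any commutative ring \cite[Chapter~1]{Reutenauer}.
  So $cu$ is a Lie polynomial modulo $m_{c-1}=cm_c$. As the Lie polynomials form a
  direct summand of $\ZZ\langle X_i\rangle$, it follows that $u$ is a Lie
  polynomial modulo $m_c$.
\end{proof}

Now let $K/k$ be a finite Galois extension with group $Q$, and assume that $K$
contains a primitive $M$-th root of unity $\zeta$. We use $\zeta$ to identify the
group $\mu_M$ with $\ZZ/M$, and we write $\chi:Q\to(\ZZ/M)^\times$ for the
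cyclotomic character. Let $S$ be a finite set of places of $k$ that contains the
archimedean places, the divisors of $M$ and the places ramified in $K$, and
such that the ring $\OO_{K,S}$ of $S$-integers of $K$ is principal. Let $\nu$ be
the number of places of $K$ above $S$.

Choose lifts $s_q\in G_k$ of the elements $q\in Q$, with $s_1=1$. For $v\in S$, fix
$G_v$, and choose a lift $s_{q,v}\in G_v$ of each $q$ in its image in $Q$. Let
$\HH\subset G_K$ be the finite set of all
\begin{equation}\label{eq:H}
  s_qs_{q'}s_{qq'}^{-1},\qquad s_{q,v}s_q^{-1}.
\end{equation}
These data are fixed in Sections~\ref{sec:setup}--\ref{sec:embedding}, and implied
constants may depend on them.

\begin{definition}
  An \emph{auxiliary prime} is a place $v\notin S$ of $k$ that splits completely
  in $K$, together with a choice of $G_v\subset G_K$, of a Frobenius lift
  $\sigma_v\in G_v$, and of an element $x_v\in I_v$ that multiplies the $M$-th
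  roots of a uniformizer by $\zeta$. For $q\in Q$, we put
  $x_{q,v}:=s_qx_vs_q^{-1}$ and $\sigma_{q,v}:=s_q\sigma_vs_q^{-1}$.
\end{definition}

In a set or tuple of auxiliary primes, the underlying places are always distinct.
For an auxiliary prime $v$, the largest quotient of $G_v$ of exponent $M$ is
$(\ZZ/M)^2$, with basis $x_v,\sigma_v$. If one of the characters
$\alpha:G_v\to\ZZ/M$ and $\beta:G_v\to\mu_M=\ZZ/M$ is unramified, the formula for
the tame symbol reads
\begin{equation}\label{eq:tame}
  \inv_v(\alpha\cup\beta)=\pm\frac1M\bigl(\alpha(x_v)\beta(\sigma_v)
  -\alpha(\sigma_v)\beta(x_v)\bigr),
\end{equation}
where the sign depends only on conventions and not on $v$.

For a finite set $T$ of auxiliary primes, let $K_T$ be the compositum of all finite
Galois extensions of $K$ with group in $\VV$ that are unramified away from $T$ and
completely split above $S$. Define $K_{T,c}$ in the same way with $\VV_c$. These
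fields are Galois over $k$. Put $\Gamma_T:=\Gal(K_T/K)$ and
$\Gamma_{T,c}:=\Gal(K_{T,c}/K)$.

We need a version of the presentation of Koch and Shafarevich
\cite[Chapter~11]{Koch}. What matters is that $\nu$ does not depend on $T$.

\begin{lemma}\label{lem:presentation}
  The homomorphism $U(Q\times T)\to\Gamma_T$ given by $t_\ell\mapsto x_\ell$ is
  surjective. Let $y_\ell$ be a preimage of $\sigma_\ell$. Then the kernel is
  normally generated by the commutators $[t_\ell,y_\ell]$, for $\ell\in Q\times T$,
  and $\nu$ further elements. The same relations present $\Gamma_{T,c}$ as a
  quotient of $U_c(Q\times T)$.
\end{lemma}

\begin{proof}
  Since $\OO_{K,S}$ is principal, the $x_\ell$ generate the abelianization of
  $\Gamma_T$. This proves surjectivity. Write $U=U(Q\times T)$, let $R$ be the
  kernel, and let $R_0\subset R$ be the normal subgroup generated by the
  $[t_\ell,y_\ell]$. As $U$ is nilpotent, it suffices to show for every prime
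  $p\mid M$ that $V:=R/R_0[R,U]R^p$ has dimension at most $\nu$ over $\FF_p$.

  The group $E:=U/R_0[R,U]R^p$ is a central extension of $\Gamma_T$ by $V$. At each
  place $w$ of $K$, the map $G_K\to\Gamma_T$ has a local lift $\psi_w$ to $E$. Above
  $S$, take the trivial one. At the place corresponding to $\ell\in Q\times T$, send
  $x_\ell,\sigma_\ell$ to the commuting elements $t_\ell,y_\ell$. Elsewhere, take an
  unramified lift. As $\mu_p\subset K$, the Hasse principle for the Brauer group
  yields a global lift $\psi:G_K\to E$.

  The local characters $\psi\psi_w^{-1}$ with values in $V$ define a continuous
  homomorphism
  \begin{equation*}
    \omega:\prod_{w\mid S}K_w^\times\times\prod_{w\nmid S}\OO_w^\times\to V.
  \end{equation*}
  The quotient of its domain by $\OO_{K,S}^\times$ is the id\`ele class group. So,
  modulo $V':=\omega(\OO_{K,S}^\times)$, the map $\omega$ comes from a character of
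  $G_K$. Twisting $\psi$ by the inverse of this character gives a homomorphism
  $G_K\to E/V'$ that sends $x_\ell$ to $t_\ell$, is unramified away from $T$, and is
  locally trivial above $S$. It is surjective and factors through $\Gamma_T$. Hence
  $V'=V$. Since $\OO_{K,S}^\times$ is generated by $\nu$ elements, the bound follows.

  Finally, $\Gamma_{T,c}$ is the largest quotient of $\Gamma_T$ in $\VV_c$.
\end{proof}

Let $\tK_T$ be the maximal abelian extension of $K_T$ of exponent $M$ that is
unramified away from $S\cup T$. It is a finite Galois extension of $k$, and it grows
with $T$. By Chebotarev's theorem, each element of $\Gal(\tK_T/K)$ is the restriction
of $\sigma_w$ for infinitely many auxiliary primes $w$.

\section{A comparison lemma}\label{sec:comparison}

Fix $1\le c\le C$. The \emph{marking} of a finite set $T$ of auxiliary primes
consists of the kernel $R$ of $U_c(Q\times T)\to\Gamma_{T,c}$ and of the classes in
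$U_c(Q\times T)/R$ of the elements $\sigma_v$, for $v\in T$, and $h\in\HH$. We study how
the marking of $T=O\cup\{w_1,\dots,w_b\}$ varies when the set $O$ of old primes is fixed
and the new primes $w_j$ vary. To compare markings, we identify $w_j$ with its index $j$.

Let $Q$ act on the variables by $q\cdot X_{q',v}=X_{qq',v}$. For
$\tau\in\gamma_c(F(Q\times O))$, let $\sum e(\ell_1,\dots,\ell_c)X_{\ell_1}\cdots
X_{\ell_c}$ be the part of degree $c$ of its Magnus expansion. For $\ell\in Q\times O$ and
$v\in O$, define
\begin{align}
  D_\ell\tau&:=\sum_{\ell_1,\dots,\ell_{c-1}}e(\ell_1,\dots,\ell_{c-1},\ell)\,
  [\cdots[[X_{1,w_1},X_{\ell_1}],X_{\ell_2}],\dots,X_{\ell_{c-1}}],\label{eq:D}\\
  u_v(\tau)&:=1+\sum_{q\in Q}\chi(q)\,q^{-1}\cdot D_{(q,v)}\tau\ \in\
  \gamma_c(U_c(Q\times T)).\label{eq:u}
\end{align}
We also regard $\tau$ as an element of $G_K$, via $t_\ell\mapsto x_\ell$.

\begin{lemma}\label{lem:comparison}
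  Let $O$ be a set of at most $n$ auxiliary primes, where $n\ge 1$, and let
  $\rho_1,\dots,\rho_b\in\Gal(\tK_O/K)$. Consider all $\tau\in\gamma_c(F(Q\times O))$ and
  all tuples $W=(w_1,\dots,w_b)$ of auxiliary primes outside $O$ such that
  \begin{equation*}
    \sigma_{w_1}=\rho_1\tau,\quad\sigma_{w_2}=\rho_2,\quad\dots,\quad\sigma_{w_b}=\rho_b
    \qquad\text{on $\tK_O$.}
  \end{equation*}
  In the marking of $O\cup W$, replace $\sigma_{w_1}$ by $\sigma_{w_1}\tau^{-1}$, and
  replace $\sigma_v$ by $\sigma_vu_v(\tau)^{-1}$ for $v\in O$. Then the number of modified
  markings obtained in this way is at most $\exp(O_b(n^{c-1}))$.
\end{lemma}

\begin{proof}
  There are only finitely many modified markings, so we may restrict to finitely many
  pairs $(\tau,W)$. Fix a reference tuple $W^*=(w_1^*,\dots,w_b^*)$, disjoint from $O$ and
  from all these $W$, with $\sigma_{w_j^*}=\rho_j$ on $\tK_O$ for all $j$.

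  The group $B:=\Gal(K_{O\cup W,c}/K_{O,c})$ is the normal subgroup of
  $\Gamma_{O\cup W,c}$ generated by the $x_{q,w_j}$. Put
  $E:=\Gal(K_{O\cup W,c}/k)/[B,B]$. Define $B^*$ and $E^*$ likewise for $W^*$, and let
  $\varphi^*:G_k\to E^*$ be the projection. The abelian normal subgroup
  $A:=B^*/[B^*,B^*]$ of $E^*$ is a $\Gal(K_{O,c}/k)$-module, which we write additively. It
  is killed by $M$ and by $\mathfrak a^c$, where $\mathfrak a$ is the augmentation ideal
  of $\ZZ[G_K]$. Let $e_j\in A$ be the image of $x_{w_j^*}$, and let $u_v\in A$ be the image
  of $u_v(\tau)$ under the presentation of $\Gamma_{O\cup W^*,c}$.

  \emph{Step 1: a global cocycle.} The element $u_v$ is fixed by $G_K$. The element $e_j$ is
  fixed by $G_{w_j^*}$. It is also fixed by $G_{w_j}$, because $\tau$ acts trivially on $A$.
  We claim that there is a cocycle $\xi:G_k\to A$ with the following properties.
  \begin{itemize}
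  \item It is unramified outside $S\cup O\cup W\cup W^*$, and its class is locally trivial
    on $S$.
  \item For $v\in O$, its class on $G_v$ is that of the unramified homomorphism
    $\sigma_v\mapsto u_v$.
  \item We have $\xi(x_{w_j})=e_j$ and $\xi(x_{w_j^*})=-e_j$ for all $j$.
  \end{itemize}
  The last condition prescribes a local class up to an unramified one. Let
  $A':=\Hom(A,\mu_M)$, with the pairing $\langle\ ,\ \rangle:A\times A'\to\ZZ/M$. At the
  places of $W\cup W^*$, the unramified classes for $A$ and $A'$ are exact annihilators of
  each other. So by the Poitou--Tate sequence \cite[(8.6.10)]{NSW}, $\xi$ exists if the
  prescribed local classes are orthogonal to every cocycle $f:G_k\to A'$ that is unramified
  outside $S\cup O$.

  At the auxiliary primes, each prescribed class comes from a character with values in
  $\ZZ/M$, through a map $\ZZ/M\to A$ that is equivariant for the decomposition group. By
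  \eqref{eq:tame}, we must therefore check that
  \begin{equation}\label{eq:orthogonal}
    \sum_{j=1}^b\langle e_j,f(\sigma_{w_j})-f(\sigma_{w_j^*})\rangle
    =\sum_{v\in O}\langle u_v,f(x_v)\rangle.
  \end{equation}
  The cocycle $f$ factors through $\Gal(\tK_O/k)$. Hence the terms with $j\ge 2$ vanish, and
  the left hand side is $\langle e_1,\rho_1f(\tau)\rangle=\langle e_1,f(\tau)\rangle$.

  Write $\tau-1=\sum_\ell(\partial_\ell\tau)(x_\ell-1)$ with the Fox derivatives
  $\partial_\ell\tau$. Then $f(\tau)=\sum_\ell(\partial_\ell\tau)f(x_\ell)$, and
  \begin{equation*}
    \partial_\ell\tau\equiv\sum e(\ell_1,\dots,\ell_{c-1},\ell)\,(x_{\ell_1}-1)\cdots
    (x_{\ell_{c-1}}-1)\pmod{\mathfrak a^c}.
  \end{equation*}
  The adjoint of $x_{\ell'}-1$ is $x_{\ell'}^{-1}-1$. On $A$, this is the map
  $a\mapsto x_{\ell'}^{-1}ax_{\ell'}a^{-1}$, which on leading terms of Magnus expansions is
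  $Z\mapsto[Z,X_{\ell'}]$. Therefore
  \begin{equation*}
    \langle e_1,f(\tau)\rangle=\sum_{\ell\in Q\times O}\langle z_\ell,f(x_\ell)\rangle,
  \end{equation*}
  where $z_\ell\in A^{G_K}$ is the image of $1+D_\ell\tau$. For $\ell=(q,v)$, we have
  $f(x_\ell)=s_qf(x_v)+(1-x_\ell)f(s_q)$, so
  \begin{equation*}
    \langle z_\ell,f(x_\ell)\rangle=\langle z_\ell,s_qf(x_v)\rangle
    =\chi(q)\langle s_q^{-1}z_\ell,f(x_v)\rangle.
  \end{equation*}
  Conjugation by $s_q$ permutes the generators of $\Gamma_{O\cup W^*,c}$ as $q$ does, modulo
  commutators. So it acts on $\gamma_c$ through this permutation. Summing over $q$ and using
  \eqref{eq:u}, we obtain \eqref{eq:orthogonal}.

  \emph{Step 2: an isomorphism $E\to E^*$.} Consider the homomorphism
  $\varphi:=\xi\cdot\varphi^*:G_k\to E^*$. It is unramified at $W^*$, and it is locally
  conjugate to $\varphi^*$ on $S$. There are elements $a_\ell\in A$ such that
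  \begin{equation}\label{eq:conjugates}
    \begin{aligned}
      \varphi(x_{q,w_j})&=\varphi^*(x_{q,w_j^*}),\\
      \varphi(x_\ell)&=a_\ell\,\varphi^*(x_\ell)\,a_\ell^{-1}&&(\ell\in Q\times O),\\
      \varphi(\sigma_v)&=a_{1,v}\,\varphi^*(\sigma_v)\,a_{1,v}^{-1}\cdot u_v&&(v\in O).
    \end{aligned}
  \end{equation}
  Hence $\varphi$ factors through $E$, and it is surjective because $\varphi^*(G_K)$ is
  nilpotent. Exchanging $W$ and $W^*$ and replacing $\tau$ by $\tau^{-1}$, we obtain a
  surjection in the other direction. So $\varphi$ induces an isomorphism $E\to E^*$.

  \emph{Step 3: counting.} Write $U:=U_c(Q\times(O\cup W))$, and let $\BB$ be the normal
  subgroup generated by the letters of the new primes. In the expansion of an element of $\BB$
  (resp.\ $[\BB,\BB]$), every non-constant monomial contains at least one (resp.\ two) new
  variables, counted with multiplicity. Hence $|\BB|\le\exp(O_b(n^{c-1}))$. Moreover, both
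  $[\BB,\BB]$ and the image of $\BB$ in $U$ modulo its centre are trivial if $c=1$, and have
  order at most $\exp(O_b(n^{c-2}))$ if $c\ge 2$. Thus we can afford $O_b(1)$ choices in $\BB$,
  and $O_b(n)$ choices in the other two groups.

  By \eqref{eq:conjugates}, the composite $U\to E\to E^*$ is determined by lifts of the $a_\ell$
  to $\BB$, taken modulo the centre of $U$. Its kernel is $R':=R[\BB,\BB]$, where $R$ is the
  kernel in the marking. On $\gamma_c(U)$, it agrees with the map given by the presentation for
  $W^*$. So it sends the modified element $\sigma_vu_v(\tau)^{-1}$ to
  $a_{1,v}\varphi^*(\sigma_v)a_{1,v}^{-1}$. It sends $\sigma_{w_1}\tau^{-1}$, the other
  $\sigma_{w_j}$ and the elements of $\HH$ into cosets of $A$ that do not depend on $(\tau,W)$.
  Therefore, modulo $[\BB,\BB]$, there are at most $\exp(O_b(n^{c-1}))$ modified markings.

  Now fix one of these. By Lemma~\ref{lem:presentation}, both $R$ and $R'/[\BB,\BB]$ are normally
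  generated by $O_b(n)$ elements. Fix such generators of $R'/[\BB,\BB]$ and lift them to $R$.
  Modulo the normal closure of these lifts, each normal generator of $R$ may be taken in
  $[\BB,\BB]$. So $R$ is determined by $O_b(n)$ choices in $[\BB,\BB]$. The same number of further
  choices determines the classes of the marked elements modulo $R$.
\end{proof}

\section{Split embedding problems with nilpotent kernel}\label{sec:embedding}

In this section, we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:good}, which says that
suitable tuples of primes occur with positive probability. The proposition is proved by induction on
the class, and the Comparison Lemma~\ref{lem:comparison} enters in the second half of the inductive step.

A \emph{pattern} of length $r$ with $d$ colours is a surjective map $a:[r]\to[d]$. Let
$\vv=(v_1,\dots,v_r)$ be a tuple of auxiliary primes, contained in a finite set $T$. Define
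\begin{equation*}
  \pi:U_c(Q\times T)\to U_c(Q\times[d])
\end{equation*}
by $t_{q,v_i}\mapsto t_{q,a(i)}$, and by $t_{q,v}\mapsto 1$ for all other $v\in T$.

\begin{definition}\label{def:good}
  For $1\le c\le C$, the tuple $\vv$ is \emph{$c$-admissible} for the pattern $a$ if $\pi$ factors
  through $\Gamma_{T,c}$, and the resulting homomorphism on $G_K$ kills $\HH$ and sends each
  $\sigma_{v_i}$ to an element $1+\delta_i$ with $\delta_i\in\LL_c(Q\times[d])$. We call
  $\delta=(\delta_1,\dots,\delta_r)$ its \emph{defect}. The tuple is \emph{$c$-good} if it is
  $c$-admissible with defect $0$. Every tuple is called $0$-good.
\end{definition}

This does not depend on $T$, and it can be read off from the marking of $T$.

\begin{remark}\label{rem:extension}
  If $\vv$ is $c$-admissible, then $\pi$ extends to a homomorphism
  \begin{equation*}
    G_k\to U_c(Q\times[d])\rtimes Q,\qquad \gamma s_q\mapsto\pi(\gamma)q\quad(\gamma\in G_K).
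  \end{equation*}
  Indeed, $\pi$ kills the elements $s_qs_{q'}s_{qq'}^{-1}$. So the identity
  $\pi(s_q\gamma s_q^{-1})=q\cdot\pi(\gamma)$ holds for the generators $\gamma=x_{q',v}$, and hence for
  all $\gamma$. For $v\in S$, the extension maps $G_v$ into $Q$, because $\pi$ kills $G_v\cap G_K$ and the
  remaining elements \eqref{eq:H}. If $\vv$ is $c$-good, then $\pi$ kills all $\sigma_{q,v_i}$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We may assume that $N\ne 1$. Take $C=m=|N|$. For each Sylow subgroup $N_p$, the augmentation ideal of
  $\FF_p[N_p]$ has vanishing $C$-th power. Hence $N\in\VV_C$. We may enlarge $K$, letting the larger Galois
  group act through the given one, and we may enlarge $S$. Indeed, at an added place, property (1) implies
  that the resulting solution of the original problem is unramified. So we may assume that we are in the
  situation of Section~\ref{sec:setup}.

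  By Proposition~\ref{prop:good} below, there is a $C$-good tuple $\vv$ for some pattern $a$ with $d$
  colours. Compose the homomorphism of Remark~\ref{rem:extension} with the map induced by the
  $Q$-equivariant surjection
  \begin{equation*}
    U_C(Q\times[d])\to N,\qquad t_{q,j}\mapsto q\cdot g_j.
  \end{equation*}
  The result $\varphi$ lifts $G_k\to Q$, satisfies (1), and is unramified outside $S$ and $\vv$. We have
  $\varphi(x_{v_i})=g_{a(i)}$ and $\varphi(\sigma_{v_i})=1$. As $a$ is surjective, this gives (2), (3) and
  the surjectivity of $\varphi$.
\end{proof}

We now define a random sequence $\mathfrak p_1,\mathfrak p_2,\dots$ of auxiliary primes. Given
$O=\{\mathfrak p_1,\dots,\mathfrak p_{n-1}\}$, pick $\rho\in\Gal(\tK_O/K)$ uniformly at random. Then let
$\mathfrak p_n\notin O$ be an auxiliary prime with $\sigma_{\mathfrak p_n}=\rho$ on $\tK_O$, selected by
some fixed rule. An \emph{increasing tuple up to $n$} is a tuple
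$(\mathfrak p_{n_1},\dots,\mathfrak p_{n_r})$ with $n_1<\dots<n_r\le n$. We call a property of $r$-tuples
\emph{frequent} if there is an $\varepsilon>0$ such that, for infinitely many $n$, the expected number of
increasing tuples up to $n$ with this property is at least $\varepsilon n^r$.

\begin{prop}\label{prop:good}
  For all $0\le c\le C$ and $d\ge 1$, there is a pattern with $d$ colours for which $c$-good tuples are
  frequent.
\end{prop}

For the proof, fix $1\le c\le C$ and $d\ge 1$, and write $\LL:=\LL_c(Q\times[d])$. For a pattern $a$ of
length $r$, let
\begin{equation*}
  \Delta_a:=\Bigl\{\delta\in\LL^r:\ \sum_{a(i)=j}\delta_i=0\text{ for all }j\in[d]\Bigr\}.
\end{equation*}

\begin{lemma}\label{lem:balanced}
  Assume that Proposition~\ref{prop:good} holds for $c-1$ and every number of colours. Then there is a
  pattern $a$ with $d$ colours, each used at least $c+2$ times, for which $c$-admissible tuples with defect
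  in $\Delta_a$ are frequent.
\end{lemma}

\begin{proof}
  Let $P:=\LL^{\nu+|\HH|+d}$. If $z$ is large enough, every function on the subsets $I\subset[z]$ of the form
  \begin{equation}\label{eq:polynomial}
    I\mapsto\sum_{\substack{J\subset I\\1\le|J|\le c+1}}p_J\qquad(p_J\in P)
  \end{equation}
  vanishes at some non-empty $I$. Indeed, Ramsey's theorem gives a set $I$ with $|P|\cdot(c+1)!$ elements on
  which $p_J$ depends only on $|J|$, and $|P|$ divides $\binom{|I|}{j}$ for $1\le j\le c+1$.

  By assumption, $(c-1)$-good tuples are frequent for some pattern of length $r'$ with set of colours
  $\mathcal C:=[z]\times[c+2]\times[d]$. For non-empty $I\subset[z]$, keep only the positions whose colour has
  its first coordinate in $I$, and recolour them by the last coordinate. This gives a pattern $a_I$, of length
  $r_I$ say, with $d$ colours, each used at least $c+2$ times.

  Let $\vv$ be a $(c-1)$-good tuple with underlying set $T$, and let $\vv_I$ be the subtuple corresponding to
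  $I$. Lift the elements $y_\ell$ and the $\nu$ further relations of Lemma~\ref{lem:presentation}, and the images
  of the elements of $\HH$, to words in $F(Q\times T)$. By Definition~\ref{def:good} and
  Remark~\ref{rem:extension}, all these words become trivial in $U_{c-1}(Q\times\mathcal C)$. By
  Lemma~\ref{lem:lie}, their images in $U_c(Q\times\mathcal C)$ lie in $1+\LL_c(Q\times\mathcal C)$.

  Let $\pi_I:U_c(Q\times T)\to U_c(Q\times[d])$ be the map attached to $\vv_I$ and $a_I$. It factors through
  $U_c(Q\times\mathcal C)$. So it sends each of our words to an element $1+\lambda(I)$, where
  $\lambda(I)\in\LL$ is a sum as in \eqref{eq:polynomial} with $|J|\le c$. In particular, it kills all
  $[t_\ell,y_\ell]$.

  Therefore, $\vv_I$ is $c$-admissible with defect in $\Delta_{a_I}$ as soon as $\nu+|\HH|+d$ elements of $\LL$
  vanish: the $\lambda(I)$ for the further relations and for $\HH$, and the $d$ sums of the $\lambda(I)$ for the
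  words $y_{1,v}$, where $v$ runs through the primes of $\vv_I$ of one colour. Together, they form a function of
  the shape \eqref{eq:polynomial}. Hence this happens for some non-empty $I$, depending on $\vv$.

  There are fewer than $2^z$ possible sets $I$, and for each of them, a given subtuple arises from at most
  $n^{r'-r_I}$ increasing tuples up to $n$. So one of the patterns $a_I$ has the required property.
\end{proof}

For a pattern $a$ of length $r$ and $\delta\in\LL^r$, let $n^r\mu_n(\delta)$ be the expected number of increasing
tuples up to $n$ that are $c$-admissible with defect $\delta$.

\begin{lemma}\label{lem:equidistribution}
  Assume that $a$ uses each colour at least $c+2$ times. If a character $\psi:\LL^r\to\mathbb C^\times$ is
  non-trivial on $\Delta_a$, then
  \begin{equation*}
    \sum_{\delta\in\LL^r}\mu_n(\delta)\psi(\delta)\to 0\qquad(n\to\infty).
  \end{equation*}
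\end{lemma}

\begin{proof}
  \emph{Step 1: a vector detected by $\psi$.} Let $J\subset[r]$ be a set of $c+1$ positions, and take a variable
  $Y_j$ and an element $q_j\in Q$ for each $j\in J$. Consider polynomials that are linear in each $Y_j$, up to
  cyclic rotation of monomials. Let $\Theta$ be the product of one variable with a Lie monomial in the others. For
  every $j\in J$, we can write $\Theta=Y_j\Theta_j$ in a unique way. Since $[Z_1,Z_2]Z_3$ and $Z_1[Z_2,Z_3]$ agree
  up to rotation, $\Theta_j$ is again a Lie monomial. Define $\theta\in\LL^r$ by
  \begin{equation}\label{eq:theta}
    \theta_j:=\chi(q_j)\,q_j^{-1}\cdot\Theta_j\bigl((X_{q_l,a(l)})_{l\in J}\bigr)\quad(j\in J),
    \qquad\theta_j:=0\quad(j\notin J).
  \end{equation}

  We claim that $\psi(\theta)\ne 1$ for some such $\theta$. The group $\Delta_a$ is generated by the vectors with a
  Lie monomial $\lambda$ at a position $i$, with $-\lambda$ at another position $i'$ of the same colour, and with
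  zeros elsewhere. Given such a vector, choose $c$ distinct positions $j\ne i,i'$ and elements $q_j$ such that the
  $c$ letters of $\lambda$ are the $X_{q_j,a(j)}$. This is possible because each colour is used at least $c+2$
  times. Let $\lambda(Y)$ be the corresponding multilinear monomial, and put $q_i=q_{i'}=1$. Then the given vector
  is the difference of the vectors \eqref{eq:theta} for $Y_i\lambda(Y)$ and for $Y_{i'}\lambda(Y)$. This proves the
  claim.

  Fix $J$, $(q_j)$ and $\Theta$ with $\eta:=\psi(\theta)\ne 1$, and let $j_0:=\max J$. Multiplying all $q_j$ on the
  left by some $q\in Q$ multiplies $\theta$ by the unit $\chi(q)$. So we may assume that $q_{j_0}=1$.

  \emph{Step 2: realizing $\theta$.} Fix the indices $n_i\le n$ at the $r-c$ positions
  $i\notin J\setminus\{j_0\}$. Let $\Omega$ be the set of ways to complete them to an increasing sequence
  $n_1<\dots<n_r$, so that $|\Omega|\le n^c$. For $\omega\in\Omega$, let $\vv_\omega$ be the resulting tuple, and put
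  \begin{equation*}
    \Sigma:=\sum_{\substack{\omega\in\Omega\\ \vv_\omega\text{ $c$-admissible}}}\psi(\text{defect of }\vv_\omega).
  \end{equation*}
  It suffices to show that the expectation of $|\Sigma|$ is $o(n^c)$, uniformly in the fixed indices.

  We condition on $O:=\{\mathfrak p_l:l<n_{j_0}\}$. Let $W=(w_1,\dots,w_b)$ consist of the primes at the positions
  $j_0,\dots,r$. They do not depend on $\omega$, and all $\vv_\omega$ lie in $O\cup W$. For $\omega\in\Omega$, let
  $\tau_\omega\in\gamma_c(F(Q\times O))$ be an iterated commutator whose expansion has, in degree $c$, the part
  $\Theta_{j_0}$ evaluated at $Y_j=X_{q_j,v_j}$, where $\vv_\omega=(v_1,\dots,v_r)$.

  With the same evaluation, which sends $Y_{j_0}$ to $X_{1,w_1}$, we have
  \begin{equation}\label{eq:cyclic}
    D_{(q_j,v_j)}\tau_\omega=\Theta_j\qquad(j\in J\setminus\{j_0\}),
  \end{equation}
  and all other $D_\ell\tau_\omega$ vanish. Indeed, both sides of \eqref{eq:cyclic} are linear in $\Theta_{j_0}$. By
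  the Jacobi identity, we may therefore assume that
  $\Theta_{j_0}=[Y_{l_1},[Y_{l_2},\dots,[Y_{l_{c-1}},Y_j]\cdots]]$. Its only monomial ending in $Y_j$ is
  $Y_{l_1}\cdots Y_{l_{c-1}}Y_j$, and both sides equal $[\cdots[[Y_{j_0},Y_{l_1}],Y_{l_2}],\dots,Y_{l_{c-1}}]$.

  For $\epsilon\in\{0,\dots,M-1\}^\Omega$, put $\tau(\epsilon):=\prod_\omega\tau_\omega^{\epsilon_\omega}$, in some
  fixed order. If $\omega'\ne\omega$, then one of the $c$ primes occurring in $\tau_{\omega'}$ does not belong to
  $\vv_\omega$. Hence, by \eqref{eq:u}, \eqref{eq:theta} and \eqref{eq:cyclic}, the map $\pi$ attached to
  $\vv_\omega=(v_1,\dots,v_r)$ satisfies
  \begin{equation}\label{eq:effect}
    \pi(\tau(\epsilon))=1+\epsilon_\omega\theta_{j_0},\qquad
    \pi(u_{v_i}(\tau(\epsilon)))=1+\epsilon_\omega\theta_i\quad(i<j_0).
  \end{equation}

  \emph{Step 3: cancellation.} Given $O$, the restrictions of $\sigma_{w_1},\dots,\sigma_{w_b}$ to $\tK_O$ are
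  independent and uniformly distributed in $\Gal(\tK_O/K)$. For $\rho_1,\dots,\rho_b$ in this group, let
  $\Phi(\rho_1,\dots,\rho_b)$ be the maximum of $|\Sigma|$ over all tuples $W$ of auxiliary primes outside $O$ with
  these restrictions. We must bound the mean of $\Phi$. This mean does not change if we replace $\rho_1$ by
  $\rho_1\tau(\epsilon)$. So it is enough to bound the mean of $\Phi(\rho_1\tau(\epsilon),\rho_2,\dots,\rho_b)$ over
  $\epsilon$, for fixed $\rho_1,\dots,\rho_b$.

  Let $W$ have the restrictions $\rho_1\tau(\epsilon),\rho_2,\dots,\rho_b$, and modify the marking of $O\cup W$ as in
  Lemma~\ref{lem:comparison}. The modification is by elements of $\gamma_c$, so the modified marking still determines
  whether $\vv_\omega$ is $c$-admissible. If it is, then by \eqref{eq:effect} its defect is the sum of
  $\epsilon_\omega\theta$ and a vector determined by $\omega$ and the modified marking. Hence
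  \begin{equation*}
    \Sigma=\sum_{\omega\in\Omega}\beta(\omega)\,\eta^{\epsilon_\omega},
  \end{equation*}
  where $|\beta(\omega)|\le 1$, and $\beta$ lies in a set of at most $\exp(O_r(n^{c-1}))$ functions that does not
  depend on $\epsilon$ or $W$.

  Since $\eta$ is a non-trivial $M$-th root of unity, the $\eta^{\epsilon_\omega}$ are independent with mean $0$ when
  $\epsilon$ is uniformly distributed. For fixed $\beta$, Hoeffding's inequality, applied to the real and imaginary
  parts, shows that the sum exceeds $n^{c-1/4}$ in absolute value with probability at most $4\exp(-n^{c-1/2}/4)$.
  Summing over $\beta$, we find that the mean in question is at most
  \begin{equation*}
    n^{c-1/4}+4n^c\exp\bigl(O_r(n^{c-1})-n^{c-1/2}/4\bigr)=o(n^c).\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
  We use induction on $c$, for all $d$ at once. The case $c=0$ is clear. For $c\ge 1$, let $a$ be the pattern given by
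  Lemma~\ref{lem:balanced}. By Fourier inversion on $\LL^r$ and Lemma~\ref{lem:equidistribution},
  \begin{equation*}
    \mu_n(0)=\frac{1}{|\Delta_a|}\sum_{\delta\in\Delta_a}\mu_n(\delta)+o(1).
  \end{equation*}
  By Lemma~\ref{lem:balanced}, the right hand side has a positive upper limit.
\end{proof}

\section{Unramified extensions of cyclic fields}\label{sec:unramified}

To obtain imaginary as well as real quadratic fields, we need non-trivial local conditions. They are supplied by the
group $Q$ in Theorem~\ref{thm:main}.

\begin{cor}\label{cor:local}
  Let $G$ be a finite nilpotent group generated by non-trivial elements $g_1,\dots,g_d$. Let $\varphi_0:G_k\to G$ be
  any homomorphism, and let $S$ be a finite set of places containing the archimedean places and those where $\varphi_0$
  is ramified.

  Then there is a surjection $\varphi:G_k\to G$ whose restriction to $G_v$ is conjugate to that of $\varphi_0$ for all
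  $v\in S$, and which has the properties \textup{(2)} and \textup{(3)} of Theorem~\ref{thm:main}.
\end{cor}

\begin{proof}
  Apply Theorem~\ref{thm:main} to $Q:=\varphi_0(G_k)$, acting on $N:=G$ by conjugation, and compose with the
  homomorphism $G\rtimes Q\to G$ given by $(g,q)\mapsto gq$.
\end{proof}

\begin{cor}\label{cor:pairs}
  Let $G$ be a finite $p$-group with a subgroup $G'$ of index $p$. Assume that $G$ is generated by elements of order
  $p$ lying outside $G'$. Let $F_0/k$ be a cyclic extension of degree $p$, and let $S$ be a finite set of places of $k$.

  Then there are infinitely many cyclic extensions $F/k$ of degree $p$, with the same completions as $F_0$ above $S$,
  that have an everywhere unramified extension $L$, Galois over $k$, such that
  \begin{equation*}
    (\Gal(L/k),\Gal(L/F))\cong(G,G').
  \end{equation*}
  For $k=\QQ$, the assumption on $(G,G')$ is necessary for the existence of even one such pair $F\subset L$.
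\end{cor}

\begin{proof}
  Let $g_1,\dots,g_d\notin G'$ be generators of order $p$, and let $\varphi_0:G_k\to\langle g_1\rangle$ define $F_0$.
  Enlarge $S$ so that Corollary~\ref{cor:local} applies. Let $L$ be the field cut out by the resulting $\varphi$, and
  let $F:=L^{G'}$. The completions of $F$ above $S$ are those of $F_0$. All inertia groups of $L/k$ at finite places,
  and all decomposition groups at archimedean places, lie in conjugates of the $\langle g_a\rangle$. These meet the
  normal subgroup $G'$ trivially, so $L/F$ is unramified everywhere.

  By property (3), $F/k$ is ramified at some place outside $S$. Adding the ramified places to $S$ and repeating the
  construction, we obtain infinitely many fields $F$.

  Conversely, $\Gal(L/\QQ)$ is generated by the inertia groups at finite primes. If $L/F$ is unramified, each of them
  injects into $G/G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unramified}]
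  Suppose that $H$ is generated by $d\ge 1$ elements. Let $\Pi$ be the free product of $d+1$ copies of $\ZZ/p$, and let
  $\Pi'$ be the kernel of the map $\Pi\to\ZZ/p$ that is the identity on each factor. By Kurosh's theorem, $\Pi'$ is
  free, and an Euler characteristic count shows that its rank is $(p-1)d\ge d$. Choose a surjection $\Pi'\to H$, and let
  $\Pi''$ be the intersection of the $\Pi$-conjugates of its kernel.

  Then $G':=\Pi'/\Pi''$ embeds into a product of $p$ copies of $H$ and surjects onto $H$. So $G:=\Pi/\Pi''$ is a finite
  $p$-group, and it is generated by elements of order $p$ outside $G'$. Corollary~\ref{cor:pairs} gives infinitely many
  fields $F$ with an unramified $G'$-extension, and hence with an unramified $H$-extension. For $k=\QQ$ and $p=2$, take
  $S=\{\infty\}$ and let $F_0$ be real or imaginary.
\end{proof}

\section{A counterexample}\label{sec:counterexample}

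In Corollary~\ref{cor:local}, the assumption that $\varphi_0$ is unramified outside $S$ cannot be dropped. This is so
even if $G$ is abelian and $S$ contains all archimedean places and all divisors of $|G|$.

\begin{example}\label{exa:obstruction}
  Let $k=\QQ$ and $S=\{2,\infty\}$, and let $G=\ZZ/4\times\ZZ/2$ with the generators $g_1=(1,0)$ and $g_2=(1,1)$. Let
  $\varphi_0$ have trivial first component, and let its second component define $\QQ(\sqrt{-7})$. Then $\varphi_0$ is
  locally trivial at $2$, and it sends complex conjugation to $(0,1)$.

  Suppose that $\varphi:G_\QQ\to G$ has the same behaviour at $2$ and $\infty$ and satisfies \eqref{eq:inertia} at all
  odd primes. Both generators have order $4$, so every ramified prime is congruent to $1$ modulo $4$. The second
  component of $\varphi$ defines an imaginary quadratic field $\QQ(\sqrt D)$ ramified only at such primes. But then its
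  discriminant $D$ is congruent to $3$ modulo $4$, which is impossible.

  This is an obstruction of Brauer--Manin type: the quaternion algebra $(D,-1)$ would be split at all finite places and
  ramified at $\infty$.
\end{example}

\end{document}
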